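\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem{corollaryintro}[theoremintro]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\KH}{\mathrm{KH}}
\newcommand{\KW}{\mathrm{K}^{\mathrm{W}}}
\newcommand{\ZW}{\Z(i)^{\mathrm{W}}}
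\newcommand{\TC}{\mathrm{TC}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\LO}{\mathbb{L}\Omega}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Spec}{Spec}

\title{\textbf{\large FINITENESS OF $K$-THEORY AND MOTIVIC COHOMOLOGY\\ OF SINGULAR ARITHMETIC SCHEMES}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every proper scheme over $\Z$, the groups measuring the difference between algebraic $K$-theory and homotopy $K$-theory are finitely generated up to bounded torsion at finitely many primes. They are finitely generated in dimension at most three. Up to such torsion, this reduces finite generation for singular proper schemes to Bass's conjecture for regular schemes. We also compute the non-$\A^1$-invariant part of Bouis's motivic cohomology in terms of derived de Rham cohomology, at all primes beyond a bound which is linear in the $K$-theoretic degree. The main tool is an integral form of Goodwillie's theorem for abstract blowups and hyperresolutions, which is uniform under base change. It also shows that $K$-regularity spreads out from characteristic zero.
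\end{abstract}

\tableofcontents

\section{Introduction}

The conjectures of Beilinson and Lichtenbaum describe special values of zeta functions through orders and regulators of motivic cohomology groups, and so presuppose that these groups are finitely generated. For the $K$-groups of regular schemes of finite type over $\Z$, this is a conjecture of Bass \cite{Bas73}. The statement is false for singular affine schemes, as the units of $\Z[t,\varepsilon]/(\varepsilon^2)$ show. In the presence of singularities, the natural setting is therefore that of proper schemes.

Motivic cohomology of singular schemes was constructed by Elmanto--Morrow \cite{EM23} over a field, and by Bouis \cite{Bou24} in general. The complexes $\Z(i)^{\mathrm{mot}}$ are the shifted graded pieces of a filtration on $K$-theory. They map to the cdh-local complexes $\Z(i)^{\mathrm{cdh}}$ of Bachmann--Elmanto--Morrow \cite{BEM25}, which play the same role for homotopy $K$-theory. We study the fibres
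$$\KW(X):=\fib\big(\K(X)\to\KH(X)\big),\qquad \ZW(X):=\fib\big(\Z(i)^{\mathrm{mot}}(X)\to\Z(i)^{\mathrm{cdh}}(X)\big).$$
Bouis describes $\ZW$ rationally by derived de Rham cohomology, and modulo each prime by syntomic cohomology \cite[Theorem~B]{Bou24}. Finite generation requires control of all primes at once. Our first result gives this control for $K$-theory, without any hypothesis on resolution of singularities.

\begin{theoremintro}[Finite generation; see Section~\ref{subsec:devissage}]\label{thmA}
Let $X$ be a proper scheme over $\Z$. There is an integer $N\geq1$ such that, for every $n\in\Z$, the group $\KW_n(X)$ is the direct sum of a finitely generated group and of a group killed by a power of $N$. If $\dim X\leq 3$, one can take $N=1$.
\end{theoremintro}

\begin{corollaryintro}[Bass's conjecture for singular schemes; see Section~\ref{subsec:bass}]\label{corB}
Let $X$ be a proper scheme over $\Z$, of dimension $d$. Assume that the regular proper $\Z$-schemes of dimension at most $d$ have finitely generated $K$-groups. Then:
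\begin{enumerate}
\item $\K_n(X)$ is finitely generated up to bounded torsion for every $n\in\Z$;
\item $\K_n(X)[\tfrac12]$ is a finitely generated $\Z[\tfrac12]$-module for every $n\geq\max(d-1,0)$;
\item if $d\leq3$, then $\K_n(X)$ is finitely generated for every $n\in\Z$.
\end{enumerate}
Without any assumption, $\K_n(X)$ is finitely generated if $d\leq1$, or if $d=2$ and $n\leq0$.
\end{corollaryintro}

Away from small primes, we compute the groups in question. Let $X$ be a separated scheme of finite type over $\Z$. A cubical hyperresolution of $X_{\Q}$ spreads out to a finite diagram $X_\bullet$ of smooth $\Z[\frac1N]$-schemes $X_a$ over $X[\frac1N]$, for some $N\geq 1$ (Example~\ref{ex:hyper}). Put
$$\LO^{<i}(X_\bullet):=\fib\Big(R\Gamma\big(X[\tfrac1N],\LO^{<i}_{-/\Z}\big)\longrightarrow\lim_a R\Gamma\big(X_a,\Omega^{<i}_{-/\Z}\big)\Big).$$
The limit on the right is an integral model of the truncated Du Bois complex of $X_{\Q}$.

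\begin{theoremintro}[Integral structure of motivic cohomology; see Theorem~\ref{thm:motivic}]\label{thmC}
There is an integer $c\geq1$, depending only on $X_\bullet$, such that for all integers $n\geq1$, $i\geq0$ and $j\geq 2i-n$, the trace map induces an isomorphism
$$\mathrm{H}^j\big(\ZW(X)\big)\big[\tfrac1{(cn)!}\big]\cong\mathrm{H}^{j-1}\big(\LO^{<i}(X_\bullet)\big)\big[\tfrac1{(cn)!}\big].$$
In particular, if $X$ is proper, these are finitely generated $\Z[\frac1{(cn)!}]$-modules.
\end{theoremintro}

Both theorems are deduced from a comparison between $K$-theory and cyclic homology. We call a cubical diagram of schemes \emph{acyclic} if descent for abstract blowups forces descent for it (Definition~\ref{def:acyclic}). Nilpotent thickenings, abstract blowup squares and cubical hyperresolutions are examples. The value of a presheaf on such a diagram means its total fibre.

\begin{theoremintro}[Integral Goodwillie theorem; see Theorem~\ref{thm:goodwillie}]\label{thmD}
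Let $X_\bullet$ be an acyclic cube of schemes over a noetherian ring $A$. There is an integer $c\geq1$ such that, for every $A$-algebra $k$ and all integers $n\geq1$ and $j\leq n$, the groups
$$\K_j(X_{\bullet,k})\qquad\text{and}\qquad\HC_{j-1}(X_{\bullet,k})$$
are naturally isomorphic up to groups killed by a power of $(cn)!$. This power does not depend on~$k$.
\end{theoremintro}

The linear bound on the primes is optimal (Example~\ref{ex:sharp}). The uniformity in $k$ lets us treat all polynomial rings at the same time. Recall that a ring $R$ is \emph{$\K_n$-regular} if $\K_n(R)\to\K_n(R[t_1,\dots,t_r])$ is an isomorphism for every $r\geq0$.

\begin{corollaryintro}[$K$-regularity spreads out; see Section~\ref{sec:fibres}]\label{corE}
Let $R$ be a finitely generated commutative ring and $n\in\Z$. The following are equivalent:
\begin{enumerate}
\item $R\otimes\Q$ is $\K_n$-regular;
\item $R[\frac1N]$ is $\K_n$-regular for some $N\geq1$;
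\item $R/p$ is $\K_n$-regular for all but finitely many primes $p$;
\item $R/p$ is $\K_n$-regular for infinitely many primes $p$.
\end{enumerate}
\end{corollaryintro}

The same computation answers negatively the question asked at the end of \cite[Section~4.7]{Bou24}, on cdh descent for the topological cyclic homology of the special fibres (Corollary~\ref{cor:question}).

The rational form of Theorem~\ref{thmD} is due to Goodwillie \cite{Goo86} for nilpotent thickenings, and to Corti\~nas--Haesemeyer--Schlichting--Weibel \cite{CHSW08} and Land--Tamme \cite{LT19} for abstract blowups. It underlies the Hodge-theoretic study of the $K$-theory of complex singularities; see \cite{BPS26} for recent work. For nilpotent ideals, Brun \cite{Bru01} proved a $p$-adic isomorphism in a linear range of degrees, and Beilinson \cite{Bei14} a $p$-adic isogeny. Related boundedness results are due to Geisser--Hesselholt \cite{GH11}. The last remark of \cite[Section~4.6]{Bou24} gives a comparison with coefficients in the finite ad\`eles, which does not bound the exceptional primes. Integral computations for particular singular rings can be found in \cite{AGH09,Bou26}.

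Our proof combines Goodwillie's observation that the periodicity operator is killed by $w$ in weight $w$ \cite{Goo85}, the filtered cyclotomic spectra of \cite{AMMN22}, and the truncating invariants of \cite{LT19}. Working with spectra up to isogeny is also an idea of \cite{Bei14,LT19,AMMN22}. What we add is a quotient category of towers of spectra which keeps track of a linear bound on the primes, for all base changes at once. Theorem~\ref{thmA} then follows by alterations and transfers.

The results have two limitations. We prove nothing new about Bass's conjecture for regular schemes. Moreover, we are not able to show that the bounded torsion in Theorem~\ref{thmA} is finite when $\dim X\geq4$. Our argument would give this if resolution of singularities over $\Z$ were available.

\subsection*{Notation}

\noindent\textbf{Base change.} For a scheme $X$ over a ring $A$ and a commutative $A$-algebra $k$, we write $X_k$ for the derived base change. It is the usual one when $X$ is flat over $A$.

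\noindent\textbf{Bounded torsion.} An abelian group $G$ is \emph{finitely generated up to bounded torsion} if $eG$ is finitely generated for some $e\geq1$. Equivalently, $G$ is the direct sum of a free group of finite rank and of a group of finite exponent. These groups form a Serre class.

\noindent\textbf{Cyclic homology.} Hochschild homology $\HH$ is derived and relative to $\Z$. We put $\HC=\HH_{hS^1}$, $\HC^-=\HH^{hS^1}$ and $\mathrm{HP}=\HH^{tS^1}$. Topological cyclic homology $\TC$ is the integral theory.

\noindent\textbf{$K$-theory.} We use non-connective $K$-theory, and put $\K^{\mathrm{inf}}=\fib(\K\to\TC)$. The Dundas--Goodwillie--McCarthy theorem \cite[Theorem~7.0.0.2]{DGM13} states that $\K^{\mathrm{inf}}(R)\simeq\K^{\mathrm{inf}}(\pi_0R)$ for every connective ring spectrum $R$.

\noindent\textbf{Spectra.} A spectrum $Y$ is \emph{$w$-connective} if $\pi_jY=0$ for $j<w$. Actions of $S^1$ are Borel actions, and tensor products carry the diagonal action.

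\section{An integral Goodwillie theorem}

In this section, we prove Theorem~\ref{thmD}. We compare $K$-theory and cyclic homology by mapping both of them to finite approximations of negative cyclic homology.

\subsection{Truncated homotopy fixed points}

In this subsection, we introduce these approximations for a spectrum $Y$ with an $S^1$-action.

\begin{definition}
For $M\geq1$, let $S^{2M-1}$ be the unit sphere of $\mathbb{C}^M$, and put
$$F_M(Y):=\map(S^{2M-1}_+,Y)^{hS^1},\qquad Q_M(Y):=\cofib\big(Y_{hS^1}[1]\longrightarrow F_M(Y)\big).$$
The map is the norm $Y_{hS^1}[1]\to Y^{hS^1}$ followed by $Y^{hS^1}\to F_M(Y)$. The inclusions of spheres make $F_M$ and $Q_M$ into towers of exact functors.
\end{definition}

\begin{lemma}\label{lem:FQ}
Let $M\geq1$ be an integer.
\begin{enumerate}
\item If $Y$ is $w$-connective, then $F_M(Y)$ and $Q_M(Y)$ are $(w-2M+2)$-connective.
\item If $Y$ is connective and an integer $b$ kills $\pi_lY$ for all $l\leq3M$, then $b^{3M}$ kills $\pi_jF_M(Y)$ and $\pi_jQ_M(Y)$ for all $j\leq M$.
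\item The map $Q_{M+1}(Y\otimes S^1_+)\to Q_M(Y\otimes S^1_+)$ is null.
\end{enumerate}
\end{lemma}

\begin{proof}
The sphere $S^{2M-1}$ is built from $M$ free $S^1$-cells. Hence $F_M(Y)$ has a finite filtration with graded pieces $Y[-2l]$, $0\leq l<M$. This gives (1) and (2) for $F_M$. For the same reason, the norm map of $\map(S^{2M-1}_+,Y)$ is an equivalence, so that
$$Q_M(Y)\simeq(Y\otimes D_M)_{hS^1}[1],\qquad D_M:=\cofib\big(\Sph\to\map(S^{2M-1}_+,\Sph)\big).$$
The underlying spectrum of $D_M$ is $\Sph[1-2M]$, and the homotopy orbit spectral sequence gives (1) and (2) for $Q_M$. Finally, $Q_M(Y\otimes S^1_+)$ is the underlying spectrum of $Y\otimes D_M[1]$. The map $D_{M+1}\to D_M$ is null on underlying spectra, because $S^{2M-1}\to S^{2M+1}$ is nullhomotopic. This proves (3).
\end{proof}

\subsection{The Postnikov filtration}

In this subsection, we treat the map $R\to\pi_0R$, where $R$ is a connective $\mathbb{E}_1$-$\Z$-algebra. For a functor $E$, we write $E(R,\pi_0R)$ for the fibre of $E(R)\to E(\pi_0R)$.

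The Postnikov filtration $\tau_{\geq\star}R$ is a filtered $\mathbb{E}_1$-ring. By \cite[Section~3 and Appendix~A]{AMMN22}, it induces an $S^1$-equivariant filtration $\Fil^\star$ on $\THH(R)$. Its associated graded is $\THH$ of the graded ring $\bigoplus_w(\pi_wR)[w]$, and the Frobenius maps refine to compatible maps
$$\varphi_p:\Fil^w\longrightarrow(\Fil^{pw})^{tC_p}.$$
Composing with $\Fil^{pw}\to\Fil^w$, we view $\Fil^\star$ as a filtration by cyclotomic spectra. The spectrum $\Fil^w$ is $w$-connective, being a colimit of $w$-connective spectra, and $\Fil^1=\THH(R,\pi_0R)$.

\begin{lemma}\label{lem:postnikov}
Let $w\geq1$ be an integer.
\begin{enumerate}
\item The spectrum $\gr^w$ is an equivariant retract of $Y\otimes(S^1/C_w)_+$, for a connective spectrum $Y$ with $S^1$-action.
\item There is an equivalence $\TC(\gr^w)\simeq(\gr^w)_{hS^1}[1]$ over $(\gr^w)^{hS^1}$.
\item The spectrum $\TC(\Fil^w)$ is $w$-connective.
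\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $G$ be the underlying ring of $\bigoplus_w(\pi_wR)[w]$, and put $Y=\THH(G)$. The grading defines a map of $\mathbb{E}_1$-rings $G\to G\otimes\Sph[t]$, which sends weight $w$ to $G\cdot t^w$ and is split by $t\mapsto1$. The weight-$w$ part of $\THH(\Sph[t])$ is $\Sph\otimes(S^1/C_w)_+$. So the inclusion of the direct summand $\gr^w$ of $Y$ factors through $Y\otimes(S^1/C_w)_+$.

(2) Consider the equivariant cofibre sequence
\begin{equation}\label{eq:moore}
Y\otimes S^1_+\longrightarrow Y\otimes(S^1/C_w)_+\longrightarrow Y_w.
\end{equation}
The underlying spectrum of $Y_w$ is $(Y/w)[1]$, so its homotopy groups are killed by $w^2$. The spectrum $Y_w^{hS^1}$ is a limit of $w$-complete spectra, and each homotopy group of $(Y_w)_{hS^1}$ is killed by a power of $w$. Hence $Y_w^{tS^1}$ is $w$-complete. The first term of \eqref{eq:moore} has trivial Tate construction, so (1) shows that $(\gr^w)^{tS^1}$ is profinitely complete.

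By \cite[Corollary~1.5]{NS18}, the spectrum $\TC(\gr^w)$ is then the fibre of
$$\varphi-\mathrm{can}:(\gr^w)^{hS^1}\longrightarrow(\gr^w)^{tS^1}.$$
Each Frobenius $\varphi_p$ of $\gr^w$ factors through the Tate construction of the map $\Fil^{pw}/\Fil^{p(w+1)}\to\gr^w$. That map is equivariantly null, since $pw\geq w+1$. So $\TC(\gr^w)$ is the fibre of $\mathrm{can}$, as claimed.

(3) The connectivity of $\Fil^v$ tends to infinity with $v$. Hence the limits over $v$ of its homotopy fixed points, of its homotopy orbits and of its Tate constructions vanish, and
$$\TC(\Fil^w)\simeq\lim_v\TC(\Fil^w/\Fil^v).$$
Every term of this tower is $(w+1)$-connective by (2).
\end{proof}

For a $\Z$-linear stable $\infty$-category $\mathcal{C}$, the cyclotomic trace induces a map
$$\ch:\K(\mathcal{C})\longrightarrow\TC(\mathcal{C})\longrightarrow\HC^-(\mathcal{C})\longrightarrow F_M\HH(\mathcal{C}).$$
We denote its cofibre by $P_M(\mathcal{C})$. Both $P_M$ and $Q_M\HH$ are localizing invariants.

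\begin{proposition}\label{prop:uniform}
For every $M\geq1$, there is a power $e$ of $(13M)!$ with the following property. Let $E$ be one of the towers $P$ and $Q\HH$. Then, for every connective $\mathbb{E}_1$-$\Z$-algebra $R$ and every $j\leq M$, the integer $e$ kills the image of
$$\pi_jE_{4M}(R,\pi_0R)\longrightarrow\pi_jE_M(R,\pi_0R).$$
\end{proposition}

\begin{proof}
For a cyclotomic spectrum $T$, let $E'_L(T)$ be $\cofib(\TC(T)\to F_L(T))$ if $E=P$, and $Q_L(T)$ otherwise. We first prove the estimate for $E'(\Fil^1)$.

By Lemmas~\ref{lem:FQ}\,(1) and~\ref{lem:postnikov}\,(3), the spectrum $E'_M(\Fil^{3M})$ is $(M+2)$-connective. So we may replace $\Fil^1$ by $\Fil^1/\Fil^{3M}$, which is an iterated extension of the $\gr^w$ with $1\leq w<3M$. In both cases, $E'_L(\gr^w)\simeq Q_L(\gr^w)$ as towers, by Lemma~\ref{lem:postnikov}\,(2).

Let $M\leq L<4M$, and apply $Q$ to \eqref{eq:moore}. By Lemma~\ref{lem:FQ}\,(2), the integer $w^{24M}$ kills $\pi_jQ_{L+1}(Y_w)$. By Lemma~\ref{lem:FQ}\,(3), the transition map is null on the first term. Hence $w^{24M}$ kills the image of
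$$\pi_jQ_{L+1}(\gr^w)\longrightarrow\pi_jQ_L(\gr^w).$$
There are fewer than $3M$ graded pieces, and we use one transition map for each of them. It follows that $((3M)!)^{24M}$ kills the image of $\pi_jE'_{4M}(\Fil^1)\to\pi_jE'_M(\Fil^1)$.

We now pass from $\THH$ to $\HH$. We have $\HH(R)\simeq\THH(R)\otimes_{\THH(\Z)}\Z$. By B\"okstedt's computation (see \cite{BM94}), the positive homotopy groups of $\THH(\Z)$ are $\Z/i$ in degree $2i-1$, and zero in even degrees. The Postnikov filtration of $\THH(\Z)$ then shows that $\fib(\THH(R)\to\HH(R))$ is $1$-connective, with $\pi_l$ killed by $l!$. Therefore
$$D:=\fib\big(\THH(R,\pi_0R)\longrightarrow\HH(R,\pi_0R)\big)$$
is connective, and $((l+1)!)^2$ kills $\pi_lD$. By the Dundas--Goodwillie--McCarthy theorem, there is a map of towers $E'_L(\Fil^1)\to E_L(R,\pi_0R)$ with fibre $F_L(D)$ or $Q_L(D)$. By Lemma~\ref{lem:FQ}\,(2), its cokernel on $\pi_j$ for $L=4M$ is killed by a power of $(13M)!$ which does not depend on $R$. Together with the previous paragraph, this proves the result.
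\end{proof}

\subsection{Acyclic cubes}

In this subsection, we fix a noetherian ring $A$. All $A$-schemes are separated and of finite type. An \emph{abstract blowup square} is the cartesian square formed by a closed immersion $Y\to X$ and a proper map $X'\to X$ which is an isomorphism over $X\setminus Y$.

\begin{definition}[Acyclic cubes]\label{def:acyclic}
A \emph{cube} $X_\bullet$ is a contravariant functor $a\mapsto X_a$ from the subsets of a finite set to $A$-schemes. For a presheaf $E$ with values in a stable $\infty$-category, put
$$E(X_\bullet):=\fib\big(E(X_\emptyset)\longrightarrow\lim_{a\neq\emptyset}E(X_a)\big).$$
The cube is \emph{acyclic} if $E(X_\bullet)=0$ for every $E$ which vanishes on the empty scheme and sends abstract blowup squares to cartesian squares.
\end{definition}

\begin{example}[Hyperresolutions]\label{ex:hyper}
A \emph{hyperresolution} of a flat $A$-scheme $X$ is an acyclic cube with $X_\emptyset=X$, such that $X_a$ is smooth over $A$ and proper over $X$ for every $a\neq\emptyset$. Over a field of characteristic zero, such cubes are constructed in \cite[Expos\'e~I]{GNPP88} from finitely many abstract blowup squares and nilpotent thickenings. These finitely many diagrams spread out. So, for every separated scheme $X$ of finite type over $\Z$, there is an $N\geq1$ such that $X[\frac1N]$ is flat and has a hyperresolution over $\Z[\frac1N]$.
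\end{example}

We use the following form of \cite[Theorem~E]{LT19}; see Remark~1.18 and Appendix~A there for the linear variant.

\begin{theorem}[Land--Tamme]\label{thm:LT}
Let $E$ be a functor from small $A$-linear stable $\infty$-categories to a stable $\infty$-category, which sends exact sequences to fibre sequences. Assume that $E(R)\simeq E(\pi_0R)$ for every connective $\mathbb{E}_1$-$A$-algebra $R$. Then $E$ sends abstract blowup squares to cartesian squares.
\end{theorem}

\begin{remark}\label{rem:KW}
Let $X_\bullet$ be an acyclic cube and $k$ an $A$-algebra. Theorem~\ref{thm:LT} applies to $\K^{\mathrm{inf}}(-\otimes_Ak)$ and to $\KH(-\otimes_Ak)$. Hence
$$\K(X_{\bullet,k})\simeq\TC(X_{\bullet,k})\qquad\text{and}\qquad\KH(X_{\bullet,k})=0.$$
In particular, every prime which is invertible in $k$ acts invertibly on $\K(X_{\bullet,k})$. If $X_\bullet$ is a hyperresolution of $X$ and $k$ is regular noetherian, then $\KW(X_{a,k})=0$ for $a\neq\emptyset$. In this case the natural maps
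$$\KW(X_k)\longleftarrow\KW(X_{\bullet,k})\longrightarrow\K(X_{\bullet,k})$$
are equivalences.
\end{remark}

\begin{theorem}[Integral Goodwillie theorem]\label{thm:goodwillie}
Let $X_\bullet$ be an acyclic cube over $A$. There is an integer $c\geq1$ such that, for every $n\geq1$, there are an integer $M\geq1$ and a power $e$ of $(cn)!$ with the following property. For every $A$-algebra $k$ and every $j\leq n$, the trace and norm maps
$$\K_j(X_{\bullet,k})\xrightarrow{\ \ch\ }\pi_jF_M\HH(X_{\bullet,k})\xleftarrow{\ B\ }\HC_{j-1}(X_{\bullet,k})$$
have kernels killed by $e$, and satisfy $e\cdot\im(\ch)\subseteq\im(B)$ and $e\cdot\im(B)\subseteq\im(\ch)$. In particular, there is a unique isomorphism
$$\theta:\K_j(X_{\bullet,k})\big[\tfrac1{(cn)!}\big]\xrightarrow{\ \cong\ }\HC_{j-1}(X_{\bullet,k})\big[\tfrac1{(cn)!}\big]$$
such that $B\circ\theta=\ch$, and it is natural in $k$.
\end{theorem}

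\begin{proof}
A failure of the statement would be witnessed by countably many algebras, so we may let $k$ range over a fixed set. Let $\mathcal{T}$ be the stable $\infty$-category of families $E=(E_{k,M})$, indexed by $k$, of towers of spectra indexed by $M\geq1$. Call $E$ \emph{negligible with constant $c$} if, for every $M\geq1$, a single power of $(cM)!$ kills the image of
$$\pi_jE_{k,cM}\longrightarrow\pi_jE_{k,M}$$
for all $k$ and all $j\leq M$.

Negligible families form a thick subcategory. Indeed, retracts and the shift $[1]$ preserve the constant $c$, and the shift $[-1]$ replaces it by $2c$. Let $E'\to E\to E''$ be a fibre sequence whose outer terms have constants $c'$ and $c''$, and let $x\in\pi_jE_{k,c'c''M}$. A controlled multiple of $x$ lifts to $E'$ at level $c'M$, and a controlled multiple of that lift vanishes at level $M$. So $E$ has constant $c'c''$.

Let $\overline{\mathcal{T}}$ be the Verdier quotient of $\mathcal{T}$ by the negligible families. Consider the two functors
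$$\mathcal{C}\longmapsto\big(P_M(\mathcal{C}\otimes_Ak)\big)_{k,M}\qquad\text{and}\qquad\mathcal{C}\longmapsto\big(Q_M\HH(\mathcal{C}\otimes_Ak)\big)_{k,M}$$
with values in $\overline{\mathcal{T}}$. They send exact sequences to fibre sequences. If $R$ is a connective $\mathbb{E}_1$-$A$-algebra, the derived tensor products $R\otimes_Ak$ and $\pi_0R\otimes_Ak$ have the same $\pi_0$. Proposition~\ref{prop:uniform}, applied to each of them, shows that both functors invert $R\to\pi_0R$. By Theorem~\ref{thm:LT}, they vanish on $X_\bullet$. So the families $P_M(X_{\bullet,k})$ and $Q_M\HH(X_{\bullet,k})$ are negligible, with a common constant $c_0$.

Put $M=2c_0n$ and $c=2c_0^2$, and omit $X_{\bullet,k}$ from the notation. An element of $\ker(\ch)$ is the boundary of a class in $\pi_{j+1}P_M$. It is then also the boundary of the image of this class in $\pi_{j+1}P_{2n}$. As $j+1\leq2n$, it is killed by a fixed power of $M!$.

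An element of $\im(\ch)$ lifts to $\pi_jF_{c_0M}\HH$. So its class in $\pi_jQ_M\HH$ comes from $\pi_jQ_{c_0M}\HH$, and is killed by a fixed power of $(c_0M)!=(cn)!$. The corresponding multiple of the element lies in $\im(B)$. Exchanging $P$ and $Q\HH$ gives the other two assertions.
\end{proof}

\begin{example}[Optimality]\label{ex:sharp}
Consider the thickening $\Spec\Z\to\Spec\Z[x]/(x^2)$, and let $i\geq1$. The relative group $\K_{2i}$ has order $(2i)!$ by \cite{AGH09}. The weight-$w$ part of relative cyclic homology is $\mathrm{H}_{*-w+1}(C_w,\Z)$, where a generator of $C_w$ acts by $(-1)^{w-1}$. In degree $2i-1$, this is $\Z/w$ for odd $w<2i$, and $\Z/2$ for even $w\leq2i$. So the relative group $\HC_{2i-1}$ has order $(2i)!/i!$. The two groups therefore differ at every prime $p\leq i$.
\end{example}

\section{Finite generation}

In this section, we prove Theorem~\ref{thmA} and Corollary~\ref{corB}.

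\subsection{Acyclic cubes of proper schemes}

In this subsection, we show that the defect of cdh descent for the $K$-theory of proper schemes is finitely generated.

\begin{lemma}\label{lem:TCfinite}
Let $X$ be a proper scheme over $\Z[\frac1N]$. Then the groups $\HC_j(X)$ are finitely generated $\Z[\frac1N]$-modules, and the groups $\pi_j(\TC(X)/p)$ are finite for every prime $p$.
\end{lemma}

\begin{proof}
The homotopy sheaves of $\HH$ on $X$ are coherent and vanish in negative degrees. Hence $\HH(X)$ is bounded below, with finitely generated homotopy groups. The same follows for $\HC(X)$ by the homotopy orbit spectral sequence, and for $\THH(X)$ by the Postnikov filtration of $\THH(\Z)$. By \cite[Proposition~2.12]{CMM21}, on connective cyclotomic spectra, the functor $\TC/p$ agrees in any bounded range of degrees with a functor in the thick subcategory generated by the forgetful functor. Applied to a shift of $\THH(X)$, this shows that the groups $\pi_j(\TC(X)/p)$ are finitely generated over $\Z[\frac1N]$. They are killed by $p^2$, hence finite.
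\end{proof}

\begin{proposition}\label{prop:cubefg}
Let $X_\bullet$ be an acyclic cube of proper $\Z[\frac1N]$-schemes. Then $\K_j(X_\bullet)$ is a finitely generated $\Z[\frac1N]$-module for every $j\in\Z$.
\end{proposition}

\begin{proof}
By Remark~\ref{rem:KW} and Lemma~\ref{lem:TCfinite}, the group $G=\K_j(X_\bullet)$ is a $\Z[\frac1N]$-module, and $G/p$ is finite for every prime $p$. Let $e$ be as in Theorem~\ref{thm:goodwillie}. Then $\ch(eG)$ is contained in $\im(B)$, so it is finitely generated. As $e$ kills $\ker(\ch)$, the module $e^2G$ is a quotient of $\ch(eG)$. Finally, $G/e^2G$ is finite.
\end{proof}

We also need to invert integers in the base.

\begin{lemma}\label{lem:localise}
Let $X$ be a noetherian scheme and $m\geq1$. The maps $\KW(X)\to\KW(X[\frac1m])$ and $\ZW(X)\to\ZW(X[\frac1m])$ become equivalences after inverting $m$.
\end{lemma}

\begin{proof}
Rationally, these presheaves depend only on $X_{\Q}$ \cite[Section~4.6]{Bou24}. Modulo a prime $p$, they vanish on $\Z[\frac1p]$-schemes \cite[Section~3.3]{Bou24}. If $p\nmid m$, then $X[\frac1m]$ and $X[\frac1p]$ cover $X$, so the maps are equivalences modulo $p$ by Zariski descent.
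\end{proof}

\subsection{Reduction to regular schemes}\label{subsec:devissage}

In this subsection, we use alterations as a substitute for resolution of singularities.

\begin{proposition}\label{prop:devissage}
Let $E$ be $\K$ or $\KW$, and let $d\geq0$. Assume that $E(X)$ has finitely generated homotopy groups for every regular proper $\Z$-scheme $X$ of dimension at most $d$. Then, for every proper $\Z$-scheme $X$ of dimension at most $d$, the groups $E_n(X)$ are finitely generated up to bounded torsion. They are finitely generated if $d\leq3$.
\end{proposition}

\begin{proof}
Call $X$ \emph{good} if all the groups $E_n(X)$ lie in the Serre class under consideration. The total fibre of $E$ on an abstract blowup square of proper $\Z$-schemes has finitely generated homotopy groups, by Proposition~\ref{prop:cubefg} and Remark~\ref{rem:KW}. So if three schemes in such a square are good, so is the fourth.

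We argue by induction on the dimension. By the previous paragraph, we may replace $X$ by $X_{\mathrm{red}}$, and then by its irreducible components. We may thus assume that $X$ is integral. Similarly, goodness is invariant under proper birational maps of integral schemes, because the exceptional loci have smaller dimension. If $d\leq3$, then $X$ has a regular proper birational model by Cossart--Piltant \cite[Theorem~1.1]{CP19}, and we are done.

In general, there is an alteration $X'\to X$ with $X'$ regular, by de Jong \cite[Theorems~4.1 and~8.2]{dJ96}. Let $r$ be its degree. By Raynaud--Gruson \cite[Th\'eor\`eme~5.2.2]{RG71}, there is a blowup $X_1\to X$ such that the strict transform $\pi:X'_1\to X_1$ is flat, hence finite flat of degree $r$. The map $X'_1\to X'$ is proper and birational, so $X'_1$ is good.

Since $E$ is a localizing invariant, there is a transfer $\pi_*$, and $\pi_*\pi^*$ is multiplication by the class $[\pi_*\mathcal{O}]\in\K_0(X_1)$. The difference $[\pi_*\mathcal{O}]-r$ vanishes on each member of a finite open cover, so it is nilpotent. Hence $[\pi_*\mathcal{O}]$ divides some power $r^s$ in $\K_0(X_1)$. It follows that multiplication by $r^s$ on $E_n(X_1)$ factors through $E_n(X'_1)$. So $X_1$ is good, and so is $X$.
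\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
The spectrum $\KW$ vanishes on regular noetherian schemes. By Proposition~\ref{prop:devissage}, the group $\KW_n(X)$ is the direct sum of a free group of finite rank and of a group $T_n$ of finite exponent, and $T_n$ is finite if $\dim X\leq3$. Choose $N$ and a hyperresolution $X_\bullet$ of $X[\frac1N]$. Then $\KW_n(X)[\frac1N]\cong\K_n(X_\bullet)$ by Lemma~\ref{lem:localise} and Remark~\ref{rem:KW}. By Proposition~\ref{prop:cubefg}, the prime-to-$N$ part of $T_n$ is finite.
\end{proof}

\subsection{Bass's conjecture for singular schemes}\label{subsec:bass}

In this subsection, we deduce Corollary~\ref{corB}. In high degrees, \'etale descent controls the bounded torsion.

\begin{lemma}\label{lem:selmer}
Let $X$ be a proper $\Z$-scheme of dimension $d$, and $p$ an odd prime. Then $\K_n(X)/p$ is finite for every $n\geq\max(d-1,0)$.
\end{lemma}

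\begin{proof}
The residue fields of $X$ of characteristic different from $p$ have $p$-cohomological dimension at most $d+1$, and those of characteristic $p$ have $p$-rank at most $d$. By \cite[Theorem~1.2]{CM21}, the map from $\K(X)$ to Selmer $K$-theory $\K^{\mathrm{Sel}}(X)$ is then an isomorphism on $p$-local homotopy groups in the stated degrees. There is a fibre sequence
$$L_1\K^{\mathrm{inf}}(X)/p\longrightarrow\K^{\mathrm{Sel}}(X)/p\longrightarrow\TC(X)/p,$$
where $L_1$ is localisation at complex $K$-theory. By Lemma~\ref{lem:TCfinite}, it suffices to prove that the first term has finite homotopy groups.

The presheaf $L_1\K^{\mathrm{inf}}/p$ is an \'etale hypersheaf on $X$ by \cite[Theorem~1.3]{CM21}. By \cite{CMM21}, the functor $\K^{\mathrm{inf}}/p$ commutes with filtered colimits, and vanishes on strictly henselian local rings of residue characteristic $p$. On $X[\frac1p]$ it is $\K/p$. By Gabber--Suslin rigidity, the homotopy sheaves of $L_1\K^{\mathrm{inf}}/p$ are therefore the extensions by zero of the sheaves $\mu_p^{\otimes i}$ on $X[\frac1p]$, in degrees $2i$. These sheaves are constructible. Their cohomology groups are finite, by properness and the finiteness theorem for constructible sheaves on $\Spec\Z$ \cite[Theorem~II.3.1]{Mil06}. As $p$ is odd, the scheme $X$ has finite $p$-cohomological dimension. The descent spectral sequence then gives the result.
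\end{proof}

\begin{proof}[Proof of Corollary~\ref{corB}]
Parts (1) and (3) are Proposition~\ref{prop:devissage} for $E=\K$. Part (2) follows from (1) and Lemma~\ref{lem:selmer}, since a $p$-group $T$ of finite exponent with $T/p$ finite is finite.

If $d\leq1$, the assumption is a theorem of Quillen \cite{Qui73,Gra82}. By Theorem~\ref{thmA}, the groups $\KH_n$ of proper schemes of dimension at most one are then finitely generated as well. Now let $d=2$, and let $X'\to X_{\mathrm{red}}$ be a resolution. The negative $K$-groups of $X'$ vanish. The group $\K_0(X')$ is finitely generated, because the Picard group of $X'$ is, and so is $\mathrm{CH}_0(X')$ by \cite{KS86}. By cdh descent, $\KH_n(X)$ is finitely generated for $n\leq0$. We conclude by Theorem~\ref{thmA}.
\end{proof}

\section{Integral structure of motivic cohomology}

In this section, we show that the isomorphism $\theta$ respects weights. We use the following results.

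By \cite[Section~4.5]{Bou24}, the motivic filtration induces an $\mathbb{N}$-indexed filtration on $\KW(X)$, with graded pieces $\ZW(X)[2i]$. Its $i$-th step is $(i-\dim X-2)$-connective if $X$ is noetherian. The spectrum $\HC[1]=\fib(\HC^-\to\mathrm{HP})$ carries the HKR filtration \cite[Section~2.1]{Bou24}. Its graded pieces are $\LO^{<i}_{-/\Z}[2i-1]$, and its $i$-th step is $i$-connective on affine schemes.

On $\Z[\frac1m]$-schemes, there are natural Adams operations $\psi^m$ on the filtered spectra $\K[\frac1m]$, $\KH[\frac1m]$, $\HC^-$ and $\mathrm{HP}$. They act by $m^i$ on the $i$-th graded pieces, and they commute with the maps $\K\to\KH$ and $\K\to\HC^-\to\mathrm{HP}$. See \cite[Section~4.1]{Bou24} and \cite[Section~6.4]{Rak20}.

\begin{lemma}\label{lem:adams}
On $\Z[\frac1m]$-schemes, the operation $\psi^m$ on $\HC^-$ extends naturally along the map $\HC^-\to F_M\HH$.
\end{lemma}

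\begin{proof}
Let $[m]^*$ denote restriction along the $m$-th power map of $S^1$. The operation of \cite{Rak20} is induced by a natural equivariant map $\HH\to[m]^*\HH$, together with the equivalence $Y^{hS^1}\simeq([m]^*Y)^{hS^1}$ for $\Z[\frac1m]$-linear $Y$. It suffices to extend this equivalence to $F_M$.

Raising coordinates to the $m$-th power and normalising defines self-maps of the spheres $S^{2M-1}$. They are compatible as $M$ varies, and semilinear for $[m]$. They induce maps $F_M(Y)\to F_M([m]^*Y)$, whose limit is the above equivalence. On the graded piece $Y[-2l]$, these maps are multiplication by $m^l$, so they are equivalences.
\end{proof}

\begin{theorem}\label{thm:motivic}
Let $X_\bullet$ be a hyperresolution of a flat $\Z[\frac1N]$-scheme $X$. There is an integer $c\geq1$ with the following property. Let $k$ be $\Z[\frac1N]$, or a field in which $N$ is invertible. Then, for all $n\geq1$, $i\geq0$ and $j\geq2i-n$, the map $\theta$ induces an isomorphism
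$$\mathrm{H}^j\big(\ZW(X_k)\big)\big[\tfrac1{(cn)!}\big]\cong\mathrm{H}^{j-1}\big(\LO^{<i}_{-/\Z}(X_{\bullet,k})\big)\big[\tfrac1{(cn)!}\big].$$
\end{theorem}

\begin{proof}
Consider the filtered spectra $\KW(X_k)$ and $\HC(X_{\bullet,k})[1]$. There is an integer $d\geq0$, independent of $k$, such that their $i$-th steps are $(i-d)$-connective. For the second one, this follows from finite affine covers of the schemes $X_a$. Let $c\geq d+3$ be as in Theorem~\ref{thm:goodwillie}. By Remark~\ref{rem:KW}, the map $\theta$ identifies the homotopy groups of these two spectra in degrees at most $n$, after inverting $(cn)!$.

It remains to show that both spectral sequences degenerate in these degrees, and that $\theta$ identifies the two filtrations. This can be checked after localising at each prime $p>cn$. Let $m\geq2$ be a primitive root modulo $p$. Replacing $k$ by $k[\frac1m]$ does not change the $p$-localisations of the two filtered spectra. For $\KW$ this is Lemma~\ref{lem:localise}, and for $\HC$ it is base change for the cotangent complex. We may therefore assume that $m$ is invertible in $k$.

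By Lemma~\ref{lem:adams}, the maps $\ch$ and $B$ commute with $\psi^m$. As $B$ is injective $p$-locally, so does $\theta$. On the homotopy groups of the $i$-th graded pieces, the operator $\psi^m-m^i$ is nilpotent, since these pieces are finite limits of spectra on which it is null.

Only the weights $0\leq i\leq n+d+1$ contribute in degrees at most $n+1$. Since $p-1>n+d+1$, the corresponding integers $m^i$ are distinct modulo $p$. Hence all differentials in this range vanish $p$-locally. Moreover, each homotopy group in degree at most $n$ is the direct sum of the generalised eigenspaces of $\psi^m$. The $i$-th step of its filtration is the sum of those with eigenvalue $m^{i'}$, $i'\geq i$. So $\theta$ identifies the filtrations. The result follows by taking the $i$-th graded piece in degree $2i-j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Apply Theorem~\ref{thm:motivic} with $k=\Z[\frac1N]$ and $c\geq N$, and use Lemma~\ref{lem:localise}. If $X$ is proper, then $\LO^{<i}(X_\bullet)$ has finitely generated cohomology over $\Z[\frac1N]$, by the Hodge filtration.
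\end{proof}

\section{Comparison with the special fibres}\label{sec:fibres}

In this section, we exploit the uniformity of Theorem~\ref{thm:goodwillie} in the algebra $k$.

Let $R$ be a finitely generated commutative ring. Choose a hyperresolution $X_\bullet$ of $\Spec R[\frac1{N_0}]$ over $\Z[\frac1{N_0}]$, and let $c$ be its constant. Put $H:=\HH(X_\bullet)$. This spectrum is bounded below. Its homotopy groups are finitely generated $R[\frac1{N_0}]$-modules, because each $X_a$ is proper over $R[\frac1{N_0}]$. For every $\Z[\frac1{N_0}]$-algebra $k$, the K\"unneth formula gives an equivariant equivalence
\begin{equation}\label{eq:kunneth}
\HH(X_{\bullet,k})\simeq H\otimes_{\Z}\HH(k).
\end{equation}
Let $\nu\in\Z\cup\{\infty\}$ be the least degree in which $\pi_*H\otimes\Q$ is nonzero.

\begin{proof}[Proof of Corollary~\ref{corE}]
Let $n'=\max(n,1)$. By generic freeness, we can choose a multiple $N$ of $N_0\cdot(cn')!$ such that $\pi_jH[\frac1N]$ is a free $\Z[\frac1N]$-module for every $j<n$. Let $k$ be $\Z[\frac1N]$, $\Q$, or $\F_p$ with $p\nmid N$. We claim that
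$$R\otimes k\text{ is }\K_n\text{-regular}\quad\Longleftrightarrow\quad\nu\geq n.$$
The claim implies the corollary. For the implication $(2)\Rightarrow(1)$, we use in addition that $\K_n$-regularity passes to localisations \cite{Vor79}.

A $\K_n$-regular ring is $\K_j$-regular for all $j\leq n$ \cite{Vor79}, and $\KH$ is $\A^1$-invariant. So $R\otimes k$ is $\K_n$-regular if and only if the maps
$$\KW_j(R\otimes k)\longrightarrow\KW_j(R\otimes k[t_1,\dots,t_r])$$
are isomorphisms for all $j\leq n$ and all $r$. The integer $(cn')!$ is invertible in $k$. By Remark~\ref{rem:KW} and Theorem~\ref{thm:goodwillie}, these maps are identified with
$$\HC_{j-1}(X_{\bullet,k})\longrightarrow\HC_{j-1}(X_{\bullet,k[t_1,\dots,t_r]}).$$
Write $\HH(\Z[t_1,\dots,t_r])=\Z\oplus I_r$. The condition becomes that $(\HH(X_{\bullet,k})\otimes_{\Z}I_r)_{hS^1}$ is $n$-connective for all $r$. Each $I_r$ is connective, and $I_1$ has $\Z\otimes S^1_+$ as a direct summand. So the condition holds if and only if $\HH(X_{\bullet,k})$ is $n$-connective.

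If $\nu\geq n$, this holds by \eqref{eq:kunneth} and the choice of $N$. If $\nu<n$, then $\pi_\nu\HH(X_{\bullet,k})=\pi_\nu H\otimes k$, which is nonzero by freeness. This proves the claim.
\end{proof}

Bouis asks in \cite[Section~4.7]{Bou24} whether the presheaf $\big(\prod_p\Fil^\star_{\mathrm{BMS}}\TC(-_{\F_p})\big)_{\Q}$ is a cdh sheaf. We show that its zeroth step fails descent for every affine scheme with singular generic fibre.

\begin{corollary}\label{cor:question}
If $R\otimes\Q$ is not regular, then $\big(\prod_p\TC(X_{\bullet,\F_p};\Z_p)\big)_{\Q}$ is nonzero. In particular, the presheaf $\big(\prod_p\TC(-_{\F_p};\Z_p)\big)_{\Q}$ is not a cdh sheaf.
\end{corollary}

\begin{proof}
If $\nu$ were infinite, then $R\otimes\Q$ would be $\K_n$-regular for all $n$ by the previous proof, hence regular by \cite{CHW08}. So $\nu$ is finite. Let $p$ be a sufficiently large prime. By Theorem~\ref{thm:goodwillie} and \eqref{eq:kunneth}, the spectrum $\K(X_{\bullet,\F_p})$ is $(\nu+1)$-connective, and
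$$\K_{\nu+1}(X_{\bullet,\F_p})\cong\pi_\nu H\otimes\F_p\neq0.$$
This group is unchanged by $p$-completion, so it is also $\pi_{\nu+1}\TC(X_{\bullet,\F_p};\Z_p)$. A product of nonzero $\F_p$-vector spaces over infinitely many primes contains an element of infinite order.
\end{proof}

\end{document}
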